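\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathptmx}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\def\dem{\noindent{\sc Proof.~}}
\def\findem{\hfill$\square$\medskip}
\newcommand{\sect}[1]{\stepcounter{section}\vskip20pt
\centerline{\bf \S\;\thesection\ \ #1}\nobreak\vskip14pt}
\newcommand{\sub}[2]{\medskip{\bf - #1 - #2}\par\nobreak\medskip}

\def\OC{{\mathcal O}}
\def\LC{{\mathcal L}}
\def\SC{{\mathcal S}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\af{{\mathfrak a}}
\def\bg{{\mathfrak b}}
\def\lf{{\mathfrak l}}
\def\ve{\wedge}
\def\Id{{\rm id}}
\def\op{{\rm op}}
\def\cop{{\rm cop}}
\def\Br{{\rm Br}}
\def\CE{{\rm CE}}
\def\LBA{{\rm LBA}}
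\def\Kon{{\rm Kon}}

\begin{document}
\title{Kontsevich's star product\\ and quantum formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Kontsevich's star product on a formal Poisson group is the
product of a quantized formal series Hopf algebra, and that the product of every
such Hopf algebra is obtained in this way. This applies in particular to the
algebra $\OC_\hbar(G^*)$ contained in a QUE algebra $U_\hbar(\g)$. The
Etingof--Kazhdan quantizations attached to even associators are related in the
same way to Tamarkin's star products. We deduce a Duflo theorem for all
quantizations of finite-dimensional Lie bialgebras, and we show that
Kontsevich's quantization of a formal semisimple group with its standard Poisson
structure is that of Drinfeld and Jimbo.
\end{abstract}

\setcounter{section}{-1}
\sect{Introduction}

Let $k$ be a field of characteristic $0$ and set $K=k[[\hbar]]$. Let $\LBA$ be
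the category of Lie bialgebras $\af$ over $K$ which are free of finite rank and
whose cobracket $\delta$ is divisible by $\hbar$. The classical limit of $\af$ is
$(\af/\hbar\af,\delta/\hbar)$. A finite-dimensional Lie bialgebra
$(\g,\delta_\g)$ over $k$ is the classical limit of
$\g_\hbar=(\g[[\hbar]],\hbar\delta_\g)$.

The formal group $G_\af$ has the function algebra $\OC(G_\af)=U(\af)^*$, which we
identify with $K[[x_1,\dots,x_N]]$ using exponential coordinates. Its Poisson
bivector $\pi_\af$ is given by $\{f,g\}(u)=(f\otimes g)(\delta(u))$, where
$\delta$ is extended to $U(\af)$ by
\begin{equation}\label{coP}
\delta(uv)=\delta(u)\Delta(v)+\Delta(u)\delta(v).
\end{equation}
There are two general ways of quantizing this Poisson algebra.

\smallskip
\noindent(1) Etingof and Kazhdan \cite{EK1} attach to each Drinfeld associator a
{\it quantization functor} $Q$. It is given by universal formulas (see Section
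1.d), and it is an equivalence from $\LBA$ to the category of quantized universal
enveloping (QUE) algebras of finite-dimensional Lie bialgebras. The dual
$Q(\af)^*$ is a quantized formal series Hopf (QFSH) algebra.

\noindent(2) If $k\supset\mathbb R$, Kontsevich's formula \cite{Ko} attaches to
any Poisson bivector $\pi$ divisible by $\hbar$ an associative product
$f\star_\pi g=fg+\frac12\{f,g\}+\cdots$.

\smallskip
\noindent The second construction does not use the group law. It is not
functorial for Poisson maps, so it provides no coproduct. We show that the two
constructions nevertheless lead to the same algebras.

\begin{theorem}\label{thm:main}
Assume that $k\supset\mathbb R$. There is a quantization functor $Q_\Kon$ such
that for any $\af\in\LBA$, there is an isomorphism of $K$-algebras
$$Q_\Kon(\af)^*\simeq\big(\OC(G_\af),\star_{\pi_\af}\big),$$
equal to the identity modulo $\hbar$. The functor $Q_\Kon$ is obtained from an
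Etingof--Kazhdan functor by an invertible universal change of the bracket and
cobracket.

Therefore Kontsevich's product on any formal Poisson group extends to a QFSH
algebra structure quantizing this group, and any QFSH algebra is isomorphic, as
an algebra, to $(\OC(G_\af),\star_{\pi_\af})$ for some $\af\in\LBA$.
\end{theorem}

One may also prescribe the quantization functor instead of the star product.

\begin{theorem}\label{thm:EK}
Let $k$ be any field of characteristic $0$, and let $Q$ be a quantization functor
compatible with coopposites, for example the Etingof--Kazhdan functor of an even
associator. For each $N$, Tamarkin's construction yields a formality morphism
whose star product $\star'$ satisfies
$Q(\af)^*\simeq(\OC(G_\af),\star'_{\pi_\af})$ for all $\af\in\LBA$ of rank $N$, by
isomorphisms equal to the identity modulo $\hbar$.
\end{theorem}

These theorems allow one to apply formality to quantum groups.

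\begin{corollary}\label{cor:HH}
Let $Q$ be $Q_\Kon$, or a functor as in Theorem \ref{thm:EK}. The continuous
Hochschild cohomology of $Q(\af)^*$ is isomorphic, as a Gerstenhaber algebra, to
the Poisson cohomology of $G_\af$. In particular, let $G$ be the formal Poisson
group of a Lie bialgebra $\g$ and let ${\rm Cas}(G)$ be its algebra of Casimir
functions. Then the center of $Q(\g_\hbar)^*$ is isomorphic to the algebra
${\rm Cas}(G)[[\hbar]]$.
\end{corollary}

Any QUE algebra $U_\hbar(\g)$ contains a QFSH algebra $\OC_\hbar(G^*)$ quantizing
the dual group (see \cite{Dr,Ga}). In the quasitriangular case, Enriquez and
Halbout \cite{EH1} showed that its tensor square contains $\hbar\log(R)$. Theorem
\ref{thm:main} describes $\OC_\hbar(G^*)$ for an arbitrary QUE algebra, and gives
the following extension of Duflo's theorem \cite{Du}.

\begin{corollary}\label{cor:Duflo}
Assume that $k\supset\mathbb R$, and let $U_\hbar(\g)$ be any quantization of a
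finite-dimensional Lie bialgebra $\g$. There exists $\bg\in\LBA$ with classical
limit $\g^*$, such that $\OC_\hbar(G^*)\simeq(\OC(G_\bg),\star_{\pi_\bg})$. Set
$\widetilde\pi^{ij}(y)=\hbar^{-2}\pi_\bg^{ij}(\hbar y)$; this is a Poisson
structure on $S(\g)[[\hbar]]$ deforming the linear one. Then
$$U_\hbar(\g)\simeq\big(S(\g)[[\hbar]],\star_{\widetilde\pi}\big),$$
and the center of $U_\hbar(\g)$ is isomorphic, as an algebra, to the Poisson
center of $(S(\g)[[\hbar]],\widetilde\pi)$.
\end{corollary}

In the semisimple case, the algebra of Theorem \ref{thm:main} can be identified
exactly.

\begin{corollary}\label{cor:DJ}
Let $\g$ be a complex semisimple Lie algebra with its standard cobracket
$\delta(h_i)=0$, $\delta(e_i)=\frac{d_i}2e_i\ve h_i$,
$\delta(f_i)=\frac{d_i}2f_i\ve h_i$, and let $(G,\pi)$ be its formal Poisson group.
Then $(\OC(G)[[\hbar]],\star_{\hbar\pi})$ is isomorphic to the dual of the
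Drinfeld--Jimbo algebra $U_q(\g)$, with $q=e^{\hbar/2}$.
\end{corollary}

When the bracket of $\af$ vanishes, $\pi_\af$ is linear, and these statements
reduce to Kontsevich's description of enveloping algebras and to his proof of
Duflo's theorem (\cite{Ko}, Section 8). If $\g$ is quasitriangular, the results of
\cite{EEM} reduce $G^*$ and a suitable quantization of it to the linear case. We
know of no earlier comparison for general Poisson groups. We do not identify
$Q_\Kon$ with the Etingof--Kazhdan functor of a specific associator, and we do not
claim that the above isomorphisms are functorial.

The proof rests on the homotopy Gerstenhaber formality theorem of Tamarkin
\cite{Ta1}, and on its comparison with Kontsevich's theorem by Willwacher
\cite{Wi2}. The idea of relating bialgebras to Lie bialgebras through the braces
of the cobar complex comes from \cite{Ta2,Ka,Ha}. The link between homotopy
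Gerstenhaber morphisms and Poisson actions up to homotopy is due to \v Severa
\cite{Se}. We use these ideas to show that the Poisson structure classifying the
dual of a QUE algebra carries a simply transitive Poisson action. The antipode
then forces this structure to vanish at a point, so that it is multiplicative.

\medskip

Section 1 states the results on formality and quantization which we use. In
Section 2, we compute the Poisson structure classifying the dual of a QUE algebra
(Theorem \ref{thm:dual}). Theorems \ref{thm:main} and \ref{thm:EK} are derived from
this in Sections 3 and 4, and the corollaries in Section 5.

\sect{Formality morphisms and universal formulas}

We first recall the formality theorem in its homotopy Gerstenhaber form (Sections
1.a to 1.c), and then the notion of a quantization functor (Section 1.d). Over
$K$, tensor products and direct sums are completed $\hbar$-adically in each degree.

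\sub{a}{Deformations of formal series algebras}

Let $V$ be a vector space of dimension $N$, let
$\OC=S(V)^*=k[[x_1,\dots,x_N]]$, and let $T=\OC\otimes\ve V$ be the Gerstenhaber
algebra of polyvector fields. Set $C^n={\rm Hom}(S(V),S(V)^{\otimes n})$. By
transposition, $C$ is the complex of continuous Hochschild cochains of $\OC$. The
Hochschild--Kostant--Rosenberg (HKR) map identifies $T$ with the cohomology of $C$,
and also with that of its subcomplex of polydifferential operators.

A {\it deformation} $A$ of $\OC$ is an associative product on $\OC[[\hbar]]$ which
belongs to $C^2[[\hbar]]$ and reduces to the product of $\OC$. An equivalence of
deformations is an isomorphism belonging to $\Id+\hbar C^1[[\hbar]]$. We write
$C(A)$ for $C[[\hbar]]$, equipped with the Hochschild differential, the cup product
of $A$, and the braces. It is an algebra over the dg operad $\Br$ of planar brace
trees (see \cite{KS,DW}). The cohomology of $\Br$ is the Gerstenhaber operad, and
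\begin{equation}\label{deg}
\Br(n)\hbox{ is concentrated in degrees }\geq 1-n.
\end{equation}

A {\it formal Poisson structure} is an element $\pi\in\hbar T^2[[\hbar]]$ such that
$[\pi,\pi]=0$. Two of them are equivalent if they are related by an automorphism of
the $K$-algebra $\OC[[\hbar]]$ equal to the identity modulo $\hbar$. We write
$T_\pi$ for the dg Gerstenhaber algebra $(T[[\hbar]],[\pi,-])$.

\sub{b}{The Lie bialgebras $\LC_F(B)$}

For a graded space $B$, let $\LC(B)=\oplus_{p\geq1}\LC_p(B)$ be the cofree
conilpotent Lie coalgebra on $B[1]$. We call $p$ the {\it length}. The kernel of the
cobracket is $\LC_1(B)=B[1]$. For any graded Lie coalgebra $\lf$, the space
$\CE(\lf)=S^{\geq1}(\lf[1])$ is a Gerstenhaber coalgebra. If $\lf$ is a dg Lie
bialgebra, the Chevalley--Eilenberg differential makes it a dg Gerstenhaber
coalgebra.

A {\it $G_\infty$-structure} on $B$ is a differential on the Gerstenhaber coalgebra
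$\CE(\LC(B))$, and a {\it $G_\infty$-morphism} is a morphism of the resulting dg
Gerstenhaber coalgebras (see \cite{Ta1,Hi}). Their restrictions to $S^{\geq1}(B[2])$
are their $L_\infty$-parts. Both are determined by Taylor components, defined on the
spaces $\LC_{p_1}(B)\otimes\cdots\otimes\LC_{p_s}(B)$. As operations with
$n=p_1+\cdots+p_s$ arguments in $B$, these components have degree $3-n-s$ for a
structure, and $2-n-s$ for a morphism. The structures whose components vanish for
$s\geq3$ are the dg Lie bialgebra structures on $\LC(B)$ extending its cobracket.

We call {\it Deligne morphism} a quasi-isomorphism of operads $F:G_\infty\to\Br$
inducing the identity of the Gerstenhaber operad. It gives each $\Br$-algebra $B$ a
$G_\infty$-structure. By (\ref{deg}), this is a dg Lie bialgebra structure on
$\LC(B)$, which we denote by $\LC_F(B)$. Its bracket lowers the total length, and
restricts to the Gerstenhaber bracket on $B[1]$.

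We say that $F$ and $F'$ are {\it isomorphic} if there is an isomorphism of dg Lie
bialgebras $\LC_F(B)\simeq\LC_{F'}(B)$, given by operations of $\Br$ and equal to
the identity on $B[1]$. Homotopic Deligne morphisms are isomorphic. Indeed, a
homotopy integrates to a $G_\infty$-morphism with components in $\Br$ and with linear
term $\Id$, and by (\ref{deg}) its components vanish for $s\geq2$.

\sub{c}{Formality data}

We will use the following known results.

\begin{theorem}\label{thm:known}
{\rm (1) (\cite{Ta1,Hi}, see also \cite{CV})} Deligne morphisms exist. For each of
them, there is a $G_\infty$-morphism $\Phi:T\to C$ with values in polydifferential
operators, whose linear term induces the HKR isomorphism.

\noindent{\rm (2) (\cite{Wi1})} The homotopy classes of Deligne morphisms form a
torsor under the group of homotopy classes of automorphisms of $G_\infty$ acting
trivially on cohomology. This group is prounipotent (it is ${\rm GRT}_1$).

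\noindent{\rm (3) (\cite{DW})} Any Deligne morphism is homotopic to one for which the
passage from $\Br$-algebras to $G_\infty$-algebras commutes with twisting by
Maurer--Cartan elements.

\noindent{\rm (4) (\cite{Wi2})} If $k\supset\mathbb R$, there is a Deligne morphism
$F_\Kon$ such that for each $N$, one can choose $\Phi$ with $L_\infty$-part homotopic
to Kontsevich's formality morphism.
\end{theorem}

Statements (1) and (4) are often written for polynomial or smooth functions. The
formulas are polydifferential with constant coefficients, so they apply to $\OC$.

We call a pair $(F,\Phi)$ as in (1) a {\it formality datum}. The $L_\infty$-part of
$\Phi$ is Tamarkin's formality morphism. It takes a formal Poisson structure $\pi$ to
a deformation $A_\pi$, whose commutator is $\pi$ modulo $\hbar^2$. The map
$\pi\mapsto A_\pi$ is bijective on equivalence classes (\cite{Ko}, Section 4). For the
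datum of (4), $A_\pi$ is equivalent to $(\OC[[\hbar]],\star_\pi)$.

\begin{lemma}\label{lem:twist}
Let $(F,\Phi)$ be a formality datum and let $A$ be a deformation equivalent to
$A_\pi$. There is a $G_\infty$-morphism $\Psi_\pi:C(A)\to T_\pi$ whose linear term
induces, modulo $\hbar$, the inverse of the HKR isomorphism.
\end{lemma}

\dem We may assume that $A=A_\pi$. Replacing $F$ by an isomorphic Deligne morphism
does not change the $L_\infty$-part of $\Phi$, so we may assume that $F$ is as in
Theorem \ref{thm:known} (3). Let $\Psi:C\to T$ be a quasi-inverse of $\Phi$ (see
\cite{LV}, Chapter 10). As $T$ has zero differential, $\Psi\circ\Phi$ is invertible,
and we can arrange that $\Psi\circ\Phi=\Id$. Then $\Psi$ takes the Maurer--Cartan
element defining $A_\pi$ to $\pi$. Twisting $\Psi$ by this element gives $\Psi_\pi$.
\findem

Let $\iota$ be the involution $x_i\mapsto-x_i$ of $\OC$. For a deformation $A$, let
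$A^\dagger$ be the deformation obtained by transporting the product of $A^\op$ by
$\iota$.

\begin{definition}
A formality datum is {\it symmetric} if for each $\pi$, $A_\pi^\dagger$ is equivalent
to $A_{-\iota_*\pi}$.
\end{definition}

\begin{lemma}\label{lem:sym}
The datum of Theorem \ref{thm:known} {\rm(4)} is symmetric.
\end{lemma}

\dem Kontsevich's formula commutes with linear changes of coordinates, so it suffices
to recall why $f\star_{-\pi}g=g\star_\pi f$. The weight of a graph with $n$ copies of
$\pi$ is the integral of a product of $2n$ angle forms over configurations of $n$
points in the upper half-plane, the arguments being placed at $0$ and $1$. The
reflection $z\mapsto1-\bar z$ exchanges $0$ and $1$, changes the sign of each angle
form, and multiplies the orientation by $(-1)^n$.
\findem

\sub{d}{Universal formulas}

Consider the prop of Lie bialgebras over $k$, with generating object ${\bf a}$. We
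complete it with respect to the {\it order}, which is the total number of brackets and
cobrackets. A {\it universal map} between two Schur functors of ${\bf a}$ is a family
of operations of this completed prop, one for each pair of homogeneous components.
Schur functors and universal maps form a symmetric tensor category $\SC$. The maps of
order $0$ are the morphisms of Schur functors. An operation with $p\geq1$ inputs and
$b$ cobrackets has fewer than $p+b$ brackets. Therefore universal maps converge on any
topologically free Lie bialgebra over $K$ whose cobracket is divisible by $\hbar$.

A {\it quantization functor} is a Hopf algebra structure $Q({\bf a})$ on $S({\bf a})$
in $\SC$ with the following properties: modulo $\delta$, it is the enveloping algebra,
identified with $S({\bf a})$ by symmetrization; and $\Delta-\Delta^\op$ coincides on
${\bf a}$ with $\delta$, up to terms with at least two cobrackets. The functors of
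\cite{EK1} are of this form. We say that $Q$ is {\it compatible with coopposites} if
there is a universal isomorphism $Q({\bf a}^\cop)\simeq Q({\bf a})^\cop$ whose term of
order $0$ is the identity; here ${\bf a}^\cop$ has cobracket $-\delta$. By \cite{EH2},
the Etingof--Kazhdan functors of even associators have this property.

A {\it renormalization} is a continuous endomorphism $\theta$ of the completed prop
which changes the bracket and the cobracket by terms of order $>1$. It induces the
identity of the associated graded prop, so it is invertible. We write $\theta\af$ for
the module $\af$ with its new operations. Each correction to the bracket contains a
cobracket, and each correction to the cobracket contains at least two. So if $Q$ is a
quantization functor, then so is $\af\mapsto Q(\theta\af)$.

\sect{A theorem on the duals of QUE algebras}

We fix a formality datum $(F,\Phi)$ and a QUE algebra $U$, with $U/\hbar U=U(\g)$. We
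attach to $U$ a Lie bialgebra $D_F(U)$ (Section 2.a), and we show that $U^*$ is the
quantization of its formal group when the datum is symmetric (Theorem \ref{thm:dual}).

We take $V=\g$ and choose an isomorphism of modules $U\simeq S(\g)[[\hbar]]$ lifting
the symmetrization. Then $A=U^*$ is a deformation of $\OC=U(\g)^*$.

\sub{a}{The Lie bialgebra $D_F(U)$}

The formula $(u\cdot f)(v)=f(vu)$ makes $A$ a $U$-module algebra. Modulo $\hbar$, an
element $a\in\g$ acts by the left-invariant vector field $a^L$. Let $U_+$ be the
kernel of the counit, and set $\Omega(U)=\oplus_{n\geq1}U_+^{\otimes n}$, with
$U_+^{\otimes n}$ in degree $n$. We embed $\Omega(U)$ in $C(A)$ by
$$u_1\otimes\cdots\otimes u_n\mapsto
\big((f_1,\dots,f_n)\mapsto(u_1\cdot f_1)\cdots(u_n\cdot f_n)\big).$$
The Hochschild differential restricts to the cobar differential, and the cup product
restricts to concatenation, up to the usual signs. The insertion of
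$v\in U_+^{\otimes q}$ in the $i$-th argument of $u\in U_+^{\otimes p}$ is
\begin{equation}\label{ins}
(\Id^{\otimes i-1}\otimes\Delta^{(q)}\otimes\Id^{\otimes p-i})(u)\;
(1^{\otimes i-1}\otimes v\otimes1^{\otimes p-i})\in U_+^{\otimes p+q-1}.
\end{equation}
So $\Omega(U)$ is a $\Br$-subalgebra of $C(A)$; this is the structure of \cite{Ka}.
The dg Lie bialgebra $\LC_F(\Omega(U))$ is concentrated in degrees $\geq0$.

\begin{definition}
$D_F(U)$ is the module of cocycles of degree $0$ in $\LC_F(\Omega(U))$.
\end{definition}

\begin{lemma}\label{lem:D}
The cohomology of $\LC_F(\Omega(U(\g)))$ is the subspace $\g\subset U(\g)_+$, placed
in length $1$ and degree $0$. The module $D_F(U)$ is a Lie subbialgebra of
$\LC_F(\Omega(U))$. It belongs to $\LBA$, and its reduction modulo $\hbar$ is the Lie
algebra $\g$.
\end{lemma}

\dem The cohomology algebra of the cobar complex of $U(\g)$ is $\ve^{\geq1}\g$. Filter
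$\LC_F(\Omega(U(\g)))$ by length. The first page of the spectral sequence is the
Harrison complex of the free nonunital graded commutative algebra $\ve^{\geq1}\g$. Its
homology is the space of generators $\g$. This proves the first statement.

By the perturbation lemma, $\LC_F(\Omega(U))$ then contracts onto a module
$\g[[\hbar]]$ placed in degree $0$. So $D_F(U)$ is free with reduction $\g$, and
$D_F(U)^{\otimes2}$ is the module of cocycles of degree $0$ in
$\LC_F(\Omega(U))^{\otimes2}$. The bracket and the cobracket are chain maps, so they
restrict to $D_F(U)$. Modulo $\hbar$, the elements of $D_F(U)$ have length $1$. Hence
their cobracket is zero, and their bracket is the commutator of vector fields.
\findem

\sub{b}{The class of the deformation $U^*$}

Set $\af=D_F(U)$. Lifting the basis of $\g$ to $\af$, we identify $\OC(G_\af)$ with
$\OC[[\hbar]]$.

\begin{theorem}\label{thm:dual}
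If $(F,\Phi)$ is symmetric, then $U^*$ is equivalent to $A_{\pi_\af}$.
\end{theorem}

\dem Let $\pi$ be a formal Poisson structure such that $A=U^*$ is equivalent to
$A_\pi$. We will prove three statements. The first one holds for any formality datum.

\begin{proposition}\label{prop:action}
There is a Lie algebra morphism $\alpha:\af\to T^1[[\hbar]]$, equal to $a\mapsto a^L$
modulo $\hbar$, such that
\begin{equation}\label{action}
L_{\alpha(a)}\pi=(\alpha\otimes\alpha)(\delta(a))\quad\hbox{for any }a\in\af,
\end{equation}
where $L$ is the Lie derivative.
\end{proposition}

\begin{proposition}\label{prop:zero}
If $(F,\Phi)$ is symmetric, there is a point $z\in\hbar K^N$ such that $\pi(z)=0$.
\end{proposition}

\begin{proposition}\label{prop:orbit}
If $\alpha$ and $z$ are as above, then $\pi$ is equivalent to $\pi_\af$.
\end{proposition}

\noindent Since equivalent Poisson structures give equivalent deformations, these
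propositions imply the theorem.
\findem

\sub{c}{{\sc Proof of Proposition \ref{prop:action}.}}

The inclusions $\af\subset\LC_F(\Omega(U))\subset\LC_F(C(A))$ are morphisms of dg Lie
bialgebras. Composing them with the morphism of Lemma \ref{lem:twist}, we get a
morphism of dg Gerstenhaber coalgebras
$$\varphi:\CE(\af)\to\CE(\LC(T_\pi)).$$
Let $\alpha$ be its projection on the cogenerators $T_\pi[2]$. It takes $\ve^j\af$ to
$T^{2-j}[[\hbar]]$, so
$$\alpha=\alpha_1+\alpha_2,\qquad\alpha_1\in\af^*\otimes T^1[[\hbar]],\qquad
\alpha_2\in\ve^2\af^*\otimes\OC[[\hbar]].$$
By Lemmas \ref{lem:twist} and \ref{lem:D}, $\alpha_1(a)=a^L$ modulo $\hbar$.

The dual $\ve^{\geq1}\af^*$ of $\CE(\af)$ is a dg Gerstenhaber algebra. Its
differential $d_\af$ is dual to the bracket of $\af$, and its bracket $[-,-]_*$ is
dual to $\delta$. The only nonzero Taylor components of $T_\pi$ are its differential,
its product and its bracket. The components of $\varphi$ on which the last two act
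are obtained by applying $\alpha\otimes\alpha$ to the cobracket and to the coproduct
of $\CE(\af)$. So the fact that $\varphi$ is a chain map gives the Maurer--Cartan
equation
\begin{equation}\label{MC}
d_\af\alpha+[\pi,\alpha]+\tfrac12[\alpha,\alpha]=0
\end{equation}
in the tensor product of dg Gerstenhaber algebras $\ve^{\geq1}\af^*\otimes T_\pi$.
The bracket of this tensor product is the sum of two terms, induced by $[-,-]_*$ and
by the Schouten bracket $[-,-]_T$. In the language of \cite{Se}, $\alpha$ is a Poisson
action up to homotopy.

We now remove $\alpha_2$ by gauge transformations, keeping $\pi$ and $\af$ fixed. Both
$\pi$ and $[-,-]_*$ are divisible by $\hbar$. For
$\beta\in\af^*\otimes\OC[[\hbar]]$, the operator $[\beta,-]$ therefore lowers the
polyvector degree modulo $\hbar$. It is thus nilpotent modulo $\hbar$, and $\exp(\beta)$
acts on the solutions of (\ref{MC}).

Assume that $\alpha_2=\hbar^n\omega$ modulo $\hbar^{n+1}$, where $n\geq0$ and
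$\omega\in\ve^2\g^*\otimes\OC$. The component of (\ref{MC}) in
$\ve^3\af^*\otimes\OC[[\hbar]]$ is
$$d_\af\alpha_2+[\alpha_1,\alpha_2]_T+\tfrac12[\alpha_2,\alpha_2]_*=0.$$
The last term is divisible by $\hbar^{2n+1}$. So $\partial\omega=0$, where $\partial$
is the differential of the cochain complex of $\g$ with values in $\OC=U(\g)^*$. This
module is coinduced from the zero subalgebra, hence $H^2(\g,\OC)=0$. Write
$\omega=\partial b$ and take $\beta=\hbar^nb$. Then
$$d_\af\beta+[\pi,\beta]+[\alpha,\beta]=\hbar^n\partial b\quad\hbox{modulo }
\hbar^{n+1}.$$
The bracket of this element with $\beta$ vanishes modulo $\hbar^{n+1}$, because the
Schouten bracket of two functions is zero. So $\exp(\beta)$ takes $\alpha$ to
$\alpha-\hbar^n\omega$ modulo $\hbar^{n+1}$.

Doing this for $n=0,1,\dots$ and passing to the limit, we get a solution of (\ref{MC})
with $\alpha_2=0$ and with $\alpha_1$ unchanged modulo $\hbar$. The component of
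(\ref{MC}) in $\ve^2\af^*\otimes T^1[[\hbar]]$ now says that $\alpha_1$ is a Lie algebra
morphism. The component in $\af^*\otimes T^2[[\hbar]]$ is (\ref{action}). (The
cobracket of $\LC(B)$ may be multiplied by a nonzero scalar; we normalize it once and
for all so that no constant appears in (\ref{action}).)
\findem

\sub{d}{{\sc Proof of Proposition \ref{prop:zero}.}}

The transpose of the antipode of $U$ is an isomorphism $A\to A^\op$, equal to $\iota$
modulo $\hbar$. Composing it with $\iota$, we get an equivalence between $A$ and
$A^\dagger$. As the datum is symmetric, $A_\pi$ is equivalent to $A_{-\iota_*\pi}$, so
$\pi$ is equivalent to $-\iota_*\pi$. Hence there is a change of coordinates
$$\psi(x)=-x+\hbar\,h(x),\qquad h\in\OC[[\hbar]]^N,$$
such that $\psi_*\pi=-\pi$.

The map $z\mapsto\hbar h(z)/2$ is a contraction of $\hbar K^N$. Its fixed point $z$
satisfies $\psi(z)=z$. If $M$ is the Jacobian matrix of $\psi$ at $z$, then
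$$(\Id+M\otimes M)(\pi(z))=0.$$
Modulo $\hbar$, we have $M=-\Id$ and $\Id+M\otimes M=2\,\Id$. So $\pi(z)=0$.
\findem

\sub{e}{{\sc Proof of Proposition \ref{prop:orbit}.}}

Extend $\alpha$ to an action of $U(\af)$ on the commutative algebra $\OC[[\hbar]]$,
and define
$$j:\OC[[\hbar]]\to\OC(G_\af)=U(\af)^*,\qquad j(f)(u)=(\alpha(u)f)(z).$$
This is a morphism of $K$-algebras. It is the identity modulo $\hbar$, hence an
isomorphism. Let $\mu$ be the commutative product of $\OC[[\hbar]]$ and let $P$ be the
bracket defined by $\pi$. For $u\in U(\af)$, we have
$$\alpha(u)\circ P=P\circ\alpha^{\otimes2}(\Delta(u))+\mu\circ
\alpha^{\otimes2}(\delta(u)).$$
Indeed, for $u\in\af$ this is (\ref{action}), and by (\ref{coP}) the identity is stable
under products. We apply it to $f\otimes g$ and evaluate at $z$. The first term on
the right vanishes, and we get
$$j(P(f\otimes g))(u)=(j(f)\otimes j(g))(\delta(u)).$$
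So $j$ takes $\pi$ to $\pi_\af$.
\findem

\sect{Proof of Theorem \ref{thm:main}}

In view of Theorem \ref{thm:dual}, it remains to invert $D_F$ by universal formulas.

\begin{proposition}\label{prop:univ}
Let $F$ be a Deligne morphism and let $Q$ be a quantization functor. There are a
renormalization $\theta$ and a universal isomorphism $\theta\af\simeq D_F(Q(\af))$,
equal to the identity modulo $\hbar$.
\end{proposition}

\dem The cobar differential, concatenation and (\ref{ins}) define a $\Br$-algebra for
a bialgebra in any $k$-linear symmetric tensor category of the type of $\SC$. So
$\lf=\LC_F(\Omega(Q({\bf a})))$ is a dg Lie bialgebra in $\SC$, concentrated in
degrees $\geq0$. Write its differential as $d=d_0+d_+$, where $d_0$ has order $0$ and
$d_+$ has order $>0$.

The value of the complex of Schur functors $(\lf,d_0)$ on a vector space $W$ is
$\LC_F(\Omega(S(W)))$. By Lemma \ref{lem:D}, the inclusion
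$i_0:{\bf a}\to(\lf,d_0)$ is therefore a quasi-isomorphism. The category of Schur
functors is semisimple, so $i_0$ is part of a contraction $(i_0,p,H)$ with
$\Id-i_0p=d_0H+Hd_0$. The perturbation lemma gives a contraction of $(\lf,d)$ onto
${\bf a}$, with inclusion
$$i=\sum_{n\geq0}(-Hd_+)^n\,i_0.$$
This series converges for the order. The projection is still $p$, because $\lf$
vanishes in negative degrees. So $i$ identifies ${\bf a}$ with the cocycles of degree
$0$, and
$$[-,-]'=p\circ[-,-]_\lf\circ(i\otimes i),\qquad
\delta'=(p\otimes p)\circ\delta_\lf\circ i$$
satisfy the Lie bialgebra axioms in $\SC$. They define an endomorphism $\theta$ of the
completed prop, and $i$ is an isomorphism $\theta\af\simeq D_F(Q(\af))$. By Lemma
\ref{lem:D}, $i$ is the identity modulo $\hbar$.

The terms of lowest possible order in $[-,-]'$ and $\delta'$ are $c[-,-]$ and
$c'\delta$, with $c,c'\in k$. Lemma \ref{lem:D} gives $c=1$. Let us apply Proposition
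\ref{prop:action} to $U=Q(\g_\hbar)$, where $\delta_\g\neq0$. Modulo $\hbar^2$, $\pi$ is
the commutator of $U^*$, so it equals $\pi_{\g_\hbar}$. By (\ref{coP}), the Lie
derivative of $\pi_{\g_\hbar}$ along $a^L$ is $\hbar\delta_\g(a)^L$. Comparing with
(\ref{action}), we get $c'=1$. So $\theta$ is a renormalization.
\findem

Now take $F=F_\Kon$, let $Q$ be an Etingof--Kazhdan functor, and set
$$Q_\Kon(\af)=Q(\theta^{-1}\af).$$
This is a quantization functor, and $D_F(Q_\Kon(\af))\simeq\af$. By Lemma
\ref{lem:sym} and Theorem \ref{thm:dual}, $Q_\Kon(\af)^*$ is equivalent to
$(\OC(G_\af),\star_{\pi_\af})$. Transporting the Hopf structure of $Q_\Kon(\af)^*$, we
get a QFSH algebra structure on the latter. Finally, $Q$ is an equivalence of
categories and $\theta$ is invertible, so $Q_\Kon$ is an equivalence. As any QFSH
algebra is the dual of a QUE algebra, it is of the form $Q_\Kon(\af)^*$.
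\findem

\sect{Proof of Theorem \ref{thm:EK}}

We construct a symmetric formality datum adapted to $Q$. For this, we study the effect
of reflections on Deligne morphisms.

\sub{a}{Even Deligne morphisms}

The reflection of planar trees is an involution of the dg operad $\Br$. In cohomology,
it fixes the bracket and changes the sign of the product. We write $\bar B$ for the
pullback of a $\Br$-algebra $B$ by this involution. The map
$$\tau(\phi)(f_1,\dots,f_n)=(-1)^{(n-1)(n-2)/2}\phi(f_n,\dots,f_1)$$
gives isomorphisms $\overline{C(A)}\simeq C(A^\op)$ and
$\overline{\Omega(U)}\simeq\Omega(U^\cop)$. It acts on $T^n$ by $(-1)^{n-1}$.

For a Deligne morphism $F$, define $\bar F$ by
$\LC_{\bar F}(B)=\LC_F(\bar B)^\cop$, where the right side is identified with the Lie
coalgebra $\LC(B)$ by the sign $(-1)^{p-1}$ in length $p$. Thus $\bar F$ is the
composition of $F$ with the reflection of $\Br$ and with the involution of $G_\infty$
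changing the sign of the product. It is a Deligne morphism. We say that $F$ is
{\it even} if it is isomorphic to $\bar F$.

\begin{proposition}\label{prop:even}
If $Q$ is compatible with coopposites, there is an even Deligne morphism $F$ such that
$D_F(Q(\af))\simeq\af$ for any $\af\in\LBA$, by an isomorphism equal to the identity
modulo $\hbar$.
\end{proposition}

\begin{proposition}\label{prop:evensym}
If $F$ is even, then for each $N$ there is a symmetric formality datum $(F,\Phi)$.
\end{proposition}

These two propositions and Theorem \ref{thm:dual} imply Theorem \ref{thm:EK}. Both
proofs use the following standard remark.

\begin{lemma}\label{lem:sqrt}
Let $\Gamma$ be a group in which each element has a unique square root, and let $X$ be
a $\Gamma$-torsor. If $\Gamma$ and $X$ carry compatible involutions, then the involution
of $X$ has a fixed point.
\end{lemma}

\dem Let $x\in X$ and write $\bar x=x\gamma$. Then $\bar\gamma=\gamma^{-1}$, so
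$x\gamma^{1/2}$ is fixed.
\findem

\sub{b}{{\sc Proof of Proposition \ref{prop:even}.}}

By Theorem \ref{thm:known} (2) and Lemma \ref{lem:sqrt}, there is an even Deligne
morphism $F_0$. It satisfies $D_{F_0}(U^\cop)\simeq D_{F_0}(U)^\cop$, also for Hopf
algebras $U$ in $\SC$. Let $\theta$ be the renormalization attached to $(F_0,Q)$ by
Proposition \ref{prop:univ}. As $Q$ is compatible with coopposites, there is a
universal isomorphism $\theta({\bf a}^\cop)\simeq(\theta{\bf a})^\cop$. Hence there is
also a universal isomorphism
\begin{equation}\label{thetacop}
\theta^{-1}({\bf a}^\cop)\simeq(\theta^{-1}{\bf a})^\cop,
\end{equation}
whose term of order $0$ is the identity.

Let $B$ be a $\Br$-algebra. The cobracket of $\LC_{F_0}(B)$ preserves the total length
and its bracket lowers it. So a universal operation with given numbers of inputs and
outputs has only finitely many nonzero terms on given elements. We may therefore form
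the dg Lie bialgebra $\theta^{-1}\LC_{F_0}(B)$. Its cobracket differs from that of
$\LC(B)$ by terms lowering the length. Hence it is conilpotent, and the projection on
$B[1]$ induces an isomorphism of Lie coalgebras
$$\theta^{-1}\LC_{F_0}(B)\simeq\LC(B),$$
which is the identity in lengths $\leq2$.

This gives a dg Lie bialgebra structure on $\LC(B)$ whose components are operations of
$\Br$, that is, a morphism $F:G_\infty\to\Br$. The product and the bracket of $B$ are
the same as for $F_0$, so $F$ is a Deligne morphism. It is even, by (\ref{thetacop})
and because $F_0$ is even. Since $\theta^{-1}$ does not change the differential, we
have $D_F(Q(\af))\simeq\theta^{-1}D_{F_0}(Q(\af))\simeq\af$.
\findem

\sub{c}{{\sc Proof of Proposition \ref{prop:evensym}.}}

Let $B\subset C$ be the $\Br$-algebra of polydifferential operators. As $\OC$ is
commutative, $\sigma_1=\tau\circ\iota_*$ is an isomorphism $\bar B\to B$, and
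$\sigma_1^2=\Id$. Since $F$ is even, $\sigma_1$ extends to an automorphism $\sigma$ of
the dg Lie algebra $\LC_F(B)$ which changes the sign of the cobracket. Then $\sigma^2$
is an automorphism of dg Lie bialgebras, and $\sigma^2-\Id$ lowers the length.
Replacing $\sigma$ by $\sigma\circ(\sigma^2)^{-1/2}$, we may assume that
$\sigma^2=\Id$.

Let ${\rm pr}:\LC_F(B)\to B[1]$ be the projection. The average
$\frac12({\rm pr}+\sigma_1\circ{\rm pr}\circ\sigma)$ gives a new identification of
$\LC_F(B)$ with the cofree Lie coalgebra. It is the identity on $B[1]$, and it turns
$\sigma$ into the map $(-1)^{p-1}\sigma_1^{\otimes p}$ in length $p$. Let $\sigma$ act
on $\LC(T)$ by the same formula. This action preserves the standard
$G_\infty$-structure of $T$.

Choose a $\sigma_1$-equivariant contraction of $B$ onto $T$. Homotopy transfer gives a
$\sigma$-invariant $G_\infty$-structure $T'$ on the space $T$, and an equivariant
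quasi-isomorphism $T'\to B$. By Theorem \ref{thm:known} (1), there is a
$G_\infty$-isomorphism $T\to T'$ with linear term $\Id$. These isomorphisms form a
torsor under the group of automorphisms of $T$ with linear term $\Id$. Such
automorphisms are locally unipotent on $\CE(\LC(T))$, so square roots exist and are
unique in this group. By Lemma \ref{lem:sqrt}, there is an equivariant isomorphism
$T\to T'$.

The composition $\Phi:T\to T'\to B$ has an $L_\infty$-part commuting with $\sigma_1$.
Now $\sigma_1$ takes $\pi$ to $-\iota_*\pi$, and it takes the product of a deformation
$A$ to that of $A^\dagger$. So $A_\pi^\dagger=A_{-\iota_*\pi}$.
\findem

\sect{Proofs of the corollaries}

\sub{a}{{\sc Proof of Corollary \ref{cor:HH}.}}

The deformation $A=Q(\af)^*$ is equivalent to $A_{\pi_\af}$ for some formality datum.
The linear term of the morphism $C(A)\to T_{\pi_\af}$ of Lemma \ref{lem:twist} is a
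quasi-isomorphism modulo $\hbar$, hence a quasi-isomorphism. As it is part of a
$G_\infty$-morphism, it induces an isomorphism of Gerstenhaber algebras. In degree
$0$, the two cohomologies are the center of $A$ and the Poisson center of
$\OC(G_\af)$. If $\af=\g_\hbar$, the latter is ${\rm Cas}(G)[[\hbar]]$.
\findem

\sub{b}{{\sc Proof of Corollary \ref{cor:Duflo}.}}

We use two facts from \cite{Dr,Ga}. First, $\OC_\hbar(G^*)$ is the dual of a QUE algebra
with classical limit $\g^*$. Second, $U_\hbar(\g)$ is the $\hbar$-adic completion of
$\sum_{n\geq0}\hbar^{-n}J^n$, where $J$ is the maximal ideal of $\OC_\hbar(G^*)$.

By the first fact and Theorem \ref{thm:main}, we may identify $\OC_\hbar(G^*)$ with
$(\OC[[\hbar]],\star_\pi)$, where $\pi=\pi_\bg$ and $\bg$ has classical limit $\g^*$.
Then $J=(x_1,\dots,x_N,\hbar)$. Give weight $1$ to $\hbar$ and to the $x_i$, and weight
$-1$ to the $\partial/\partial x_i$. As $\pi$ is divisible by $\hbar$ and vanishes at
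$0$, all its terms have weight $\geq0$. The operator attached to a graph contracts
derivatives of its arguments and of copies of $\pi$, so it does not decrease weights.

Let $J_n$ be the set of series in $\OC[[\hbar]]$ of weight $\geq n$. We have
$J_m\star_\pi J_n\subset J_{m+n}$. If $f\in J_{n-1}$, then $x_if-x_i\star_\pi f$ belongs
to $J_n\cap\hbar\OC[[\hbar]]=\hbar J_{n-1}$. By induction, $J_n$ is the $n$-th power of
$J$ for $\star_\pi$. In the variables $y_i=x_i/\hbar$, the weight is the exponent of
$\hbar$, and the completion of $\sum\hbar^{-n}J_n$ is
$k[y_1,\dots,y_N][[\hbar]]=S(\g)[[\hbar]]$. Sums over graphs extend by continuity to this
completion, where they are given by the same formulas with $\widetilde\pi$ in place of
$\pi$. This proves that $U_\hbar(\g)\simeq(S(\g)[[\hbar]],\star_{\widetilde\pi})$.

Let $I_0$ and $I_1$ be the tangent maps at $\pi$ of Kontsevich's morphism, on functions
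and on vector fields. Write $X_f=\{f,-\}$. By \cite{Ko}, Section 8, and \cite{MT}, there
are sums over graphs $H_1,H_2$ such that
\begin{align*}
I_0(f)\star_\pi g-g\star_\pi I_0(f)&=I_1(X_f)(g),\\
I_0(fg)-I_0(f)\star_\pi I_0(g)&=H_1(X_f,g)+H_2(f,X_g).
\end{align*}
These identities extend to $S(\g)[[\hbar]]$. The operator $I_0$ on $\OC[[\hbar]]$ and the
operator $\xi\mapsto\sum_iI_1(\xi)(x_i)\,\partial/\partial x_i$ on $T^1[[\hbar]]$ are the
identity modulo $\hbar$ and do not decrease weights. Their inverses are geometric
series, so they do not decrease weights either. Hence the extension of $I_0$ is
bijective and that of $I_1$ is injective.

The first identity now shows that $I_0(f)$ is central if and only if $X_f=0$. The second
one shows that $I_0$ is multiplicative on such elements.
\findem

\sub{c}{{\sc Proof of Corollary \ref{cor:DJ}.}}

By \cite{EK2}, the Etingof--Kazhdan quantization of $\g_\hbar$ is the Drinfeld--Jimbo
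algebra with $q=e^{\hbar/2}$. As $Q_\Kon(\g_\hbar)=Q(\theta^{-1}\g_\hbar)$, the
corollary is a consequence of Theorem \ref{thm:main} and of the next lemma.

\begin{lemma}
If $\g$ is as in Corollary \ref{cor:DJ}, then $\theta\g_\hbar\simeq\g_\hbar$ for any
renormalization $\theta$.
\end{lemma}

\dem Let $\h$ be a free $K$-module of finite rank, let $\lambda\in\h^*$ and
$t\in\hbar\h$. Let $\bg(\lambda,t)=\h\oplus Ke$ be the Lie bialgebra in which $\h$ is
abelian with zero cobracket, $[h,e]=\lambda(h)e$ and $\delta(e)=e\ve t$. We first show
that $\theta$ does not change its operations. Following the element $e$ through a
composition of brackets and cobrackets, we see that the new operations are
$$[h,e]'=u(\lambda(t))\,\lambda(h)e,\qquad\delta'(e)=v(\lambda(t))\,e\ve t.$$
Here $u,v$ are power series with constant term $1$, which depend only on $\theta$.

To compute them, let $\h$ have the basis $h_1,h_2,h_3$, and set $\lambda_1=h_1^*$,
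$\lambda_2=h_2^*$, $t_1=\hbar h_3$, $t_2=\hbar h_2$. Consider the semidirect product of
$\h$ with the free Lie algebra on $e_1,e_2$, where $[h,e_i]=\lambda_i(h)e_i$. It is a Lie
bialgebra for $\delta(\h)=0$ and $\delta(e_i)=e_i\ve t_i$. Set $e_3=[e_1,e_2]$,
$\lambda_3=\lambda_1+\lambda_2$ and $t_3=t_1+t_2$. Since
$\lambda_1(t_2)=\lambda_2(t_1)=0$, we have $\delta(e_3)=e_3\ve t_3$. So this Lie
bialgebra contains $\bg(\lambda_i,t_i)$ for $i=1,2,3$.

For degree reasons, $[e_1,e_2]'$ is a multiple of $e_3$, and the factor is $1$ modulo
$\hbar$. The Jacobi and cocycle identities for the new operations then give
$$u(\hbar)(\lambda_1+\lambda_2)=\lambda_1+u(\hbar)\lambda_2,\qquad
v(\hbar)(t_1+t_2)=t_1+v(\hbar)t_2.$$
Therefore $u=v=1$.

Now let $\h$ be the Cartan subalgebra of $\g_\hbar$. Each $\h\oplus Ke_i$ and each
$\h\oplus Kf_i$ is a Lie subbialgebra of the form $\bg(\lambda,t)$, so its operations are
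unchanged in $\theta\g_\hbar$. The Lie algebra $\theta\g_\hbar$ is a deformation of $\g$,
graded by the root lattice. As $H^2(\g,\g)=0$, there is a graded Lie algebra isomorphism
$\theta\g_\hbar\to\g[[\hbar]]$, equal to the identity modulo $\hbar$. It multiplies the
$e_i$ and the $f_i$ by units. It preserves $\h$ and the simple roots, so it is the
identity on $\h$. Hence it respects the cobrackets of the generators, and therefore the
cobrackets of all elements.
\findem

\end{document}
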